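# Rosenberg's question on commuting smooth diffeomorphisms of the circle and the interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of $\mathbb Z^d$ actions by orientation-preserving $C^\infty$ diffeomorphisms of the circle, or of the closed interval, is path-connected and locally path-connected. This answers a question asked by Rosenberg in the 1970s. We also prove that every such action on the circle without a finite orbit is a limit of smooth conjugates of the corresponding action by rotations.

## 1. Introduction

Rosenberg asked whether the space of pairs of commuting $C^\infty$ circle diffeomorphisms is locally path-connected. The best previous results on spaces of $\mathbb Z^d$ actions are the following.

* On the circle and the interval, the space is path-connected in class $C^1$ (Navas [Na2]) and in class $C^{1+\mathrm{ac}}$ (Eynard-Bontemps and Navas [EN1, EN2]).
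* On the interval, it is connected in class $C^\infty$ (Bonatti and Eynard-Bontemps [BE]) and in class $C^2$ [EN1, EN2]. It is path-connected in the real-analytic class [EN2].

In class $C^\infty$, Rosenberg's question, path-connectedness on the interval, and even connectedness on the circle are listed as open in [EN2]. We settle all three.

**Theorem A.** *For every $d\ge1$, the spaces $\mathrm{Hom}(\mathbb Z^d,\mathrm{Diff}^\infty_+(S^1))$ and $\mathrm{Hom}(\mathbb Z^d,\mathrm{Diff}^\infty_+([0,1]))$ are path-connected and locally path-connected in the $C^\infty$ topology.*

**Theorem B.** *Let $f_1,\dots,f_d\in\mathrm{Diff}^\infty_+(S^1)$ commute, with rotation numbers $\alpha_1,\dots,\alpha_d$ not all rational. Then $(f_1,\dots,f_d)$ is a $C^\infty$ limit of tuples $(hR_{\alpha_1}h^{-1},\dots,hR_{\alpha_d}h^{-1})$ with $h\in\mathrm{Diff}^\infty_+(S^1)$.*

Theorem B was known for $d=1$ (Yoccoz [Yo2]) and for simultaneously Diophantine rotation numbers (Fayad and Khanin [FK]). Benhenda [Be] obtained approximation of pairs by linearizable pairs for Baire-generic $\alpha_1$. The general case is asked in [EN2].

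Eynard-Bontemps [Ey] reduced the deformation problem for smooth foliations of 3-manifolds to the path-connectedness of the space of smooth actions on the interval; see also the introduction of [EN2]. By that reduction, Theorem A gives the following.

**Corollary C.** *On a closed oriented 3-manifold, two cooriented $C^\infty$ codimension-one foliations with homotopic tangent plane fields are joined by a continuous path of $C^\infty$ foliations.*

**Method.** A diffeomorphism $e$ need not lie in a smooth flow, even near an isolated fixed point [Se]. In §3 we construct instead a smooth vector field that the centralizer of $e$ preserves modulo every power of $e-\mathrm{id}$. In the time coordinate of this field, smoothness of a deformation follows from linear conditions, so convex interpolation becomes available.

We use this to deform an action that almost satisfies some relations, by a short path, into one that satisfies them exactly. This is direct when the relators have a common fixed point (§4). Otherwise it requires an induction on scales (§5). The theorems follow in §6.

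The vector field is a global, quantitative analogue of the formal generators used for germs and their unfoldings [Ta, Ri]. In §4 we use Szekeres' construction [Sz] and the idea of regularizing by averaging along the Szekeres flow, taken from [EN1, EN2]. Lemma 2.1 is in the spirit of [Yo1, PS, Wa].

## 2. Preliminaries

Write $T_a(x)=x+a$, and let $\|\cdot\|_k$ be the $C^k$ norm. Let $\Gamma=\mathbb Z^{d+1}$, with basis $\gamma_0,\dots,\gamma_d$ and $\ell^1$ norm $|\cdot|$.

Let $\mathcal A$ be the space of homomorphisms $\rho:\Gamma\to\mathrm{Diff}^\infty_+(\mathbb R)$ with $\rho(\gamma_0)=T_1$. It is a covering of the space of circle actions, so we may work in $\mathcal A$. Let $\mathcal I$ be the space of homomorphisms $\Gamma\to\mathrm{Diff}^\infty_+([0,1])$ with $\rho(\gamma_0)=\mathrm{id}$.

In both cases put $f_i=\rho(\gamma_i)$ and $d_r(\rho,\rho')=\max_i\|\rho(\gamma_i)-\rho'(\gamma_i)\|_r$, where $r\ge1$. A set of actions is *bounded* if the numbers $f_i(0)$ are bounded and the functions $\log Df_i$ are bounded in every $C^k$.

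For $\rho\in\mathcal A$, the translation number $\alpha:\Gamma\to\mathbb R$ is a homomorphism, continuous in $\rho$. The function $\rho(\gamma)-\mathrm{id}$ takes the value $\alpha(\gamma)$, and it is everywhere positive exactly when $\alpha(\gamma)>0$. The group $\rho(\ker\alpha)$ has a common fixed point. We call $\rho$ *rational* if $\alpha(\Gamma)\subset\mathbb Q$. We also call every element of $\mathcal I$ rational.

We use the following classical results; see [Na1] for the first two.

* **Kopell [Ko].** For an abelian group of smooth diffeomorphisms of a compact interval with no interior global fixed point, every nontrivial element has no interior fixed point.
* **Denjoy.** A smooth circle diffeomorphism $f$ with irrational rotation number is topologically conjugate to the rotation. Moreover $|\log Df^q|\le\mathrm{var}\log Df$ for each denominator $q$ of a convergent.
* **Herman and Yoccoz [He, Yo1].** If the rotation number is Diophantine, the conjugacy is smooth.
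* **Yoccoz [Yo2, Ch. III].** Theorem B holds for $d=1$.
* **Dirichlet.** Given reals $t_1,\dots,t_d$ and an integer $Q\ge2$, there is an integer $1\le q\le Q^d$ such that every $qt_i$ is within $1/Q$ of an integer.

We also use the elementary **gluing principle**: a function that vanishes on a closed set $F$, is smooth off $F$, and tends to $0$ at $F$ together with all its derivatives, is smooth and flat on $F$.

**Compositions.** Let $h_j=g_j\circ\dots\circ g_1$ for $0\le j\le l$. Suppose $Dh_j(x)\le b$ for all $j$, and $|D^k\log Dg_j|\le\epsilon_js^{-k}$ at $h_{j-1}(x)$ for $1\le k\le R$. Put $S=\sum\epsilon_j$. Then, with constants depending only on $R$,
$$|D^k\log Dh_l(x)|\lesssim S(1+S)^{k-1}(b/s)^k\qquad(1\le k\le R).\tag{2.1}$$
Indeed, by induction on $k$ we have $|D^ih_j(x)|\lesssim b((1+S)b/s)^{i-1}$ for $1\le i\le k$. Apply the chain rule to each term of $\log Dh_l=\sum_j\log Dg_j\circ h_{j-1}$.

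In particular, small $C^k$ distances to translations add up under composition, up to a constant independent of the number of factors, as long as their sum is small. The same holds for distances of the derivatives to $1$, and it holds pointwise along an orbit.

**Straightening.** Let $g$ be $\delta$-close to $T_1$ in $C^k$ on $[-10,10]$, with $\delta$ small. Fix a smooth $\chi$ equal to $0$ near $0$ and to $1$ near $1$. Put $\Xi(u)=u+\chi(u)(g(u-1)-u)$ on $[0,1]$, and extend it by $\Xi T_1=g\Xi$. Then $\Xi$ is $O(\delta)$-close to the identity in $C^k$ on $[-5,5]$.

**Averaging.** Let a bounded number of commuting maps $G_i$ commute with $T_L$ and be $\delta$-close to translations in $C^k$. Suppose each $G_i^N$ is a power of $T_L$, and $N\delta$ is small. Average the maps $G-(\text{translation number of }G)$ over $G=\prod G_i^{k_i}$, $0\le k_i<N$. The result commutes with $T_L$, conjugates every $G_i$ to a translation, and is $O(N\delta)$-close to the identity in $C^k$.

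**Lemma 2.1.** *Let $f$ commute with $T_1$ and satisfy $|D\log Df|\le V$. Let $p_k/q_k$ be the convergents of its translation number $a$, and put $g_k=f^{q_k}-p_k$.*

1. *If $p_k/q_k\ne a$ and $J$ has endpoints $x$ and $g_k(x)$, then the intervals $f^j(J)$, $0\le j<q_{k+1}$, have multiplicity at most $3$ on the circle. Hence $f^j|_J$ has distortion at most $\exp(3V)$ for $j\le q_{k+1}$.*
2. *For $0\le j\le q_k$ we have $(2q_k)^{-C}\le Df^j\le(2q_k)^C$, with $C=C(V)$.*

*Proof.* If $f^j(J)$ meets $f^{j'}(J)+p$, then $|(j-j')a-p|\le|q_ka-p_k|$. The points $ja$, $0\le j<q_{k+1}$, are $|q_ka-p_k|$-separated modulo $1$. This proves (1).

Put $g_{-1}=T_{-1}$ and $\ell_k=\min|g_k-\mathrm{id}|$. Assume $p_k/q_k\neq a$. By (1), $\ell_k\lesssim Df^j\lesssim1/\ell_k$ for $j\le q_{k+1}$. Likewise $\sum_{j<q_k}Df^j\lesssim1/\ell_{k-1}$, so $|D\log Dg_k|\lesssim1/\ell_{k-1}$.

Suppose $\ell_k\le\ell_{k-1}$, and let $x$ minimize $|g_k-\mathrm{id}|$. Since $Dg_k(x)=1$, we have $|g_k-\mathrm{id}|\lesssim\ell_k$ within distance $(\ell_k\ell_{k-1})^{1/2}$ of $x$. If $a_{k+1}$ is the next partial quotient, then $g_k^{a_{k+1}+1}$ moves $x$ beyond $g_{k-1}^{-1}(x)$, hence by at least $\ell_{k-1}$. Therefore $(\ell_k\ell_{k-1})^{1/2}\lesssim a_{k+1}\ell_k$.

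So in all cases $\ell_k\gtrsim\ell_{k-1}/a_{k+1}^2$. Since $a_1\cdots a_{k+1}\le q_{k+1}$ and $2^{k/2}\le q_{k+1}$, we get $\ell_k\ge(2q_{k+1})^{-C}$. This gives (2). ∎

## 3. An almost invariant vector field

In this section $I$ is a compact interval or $\mathbb R$. In the second case all diffeomorphisms commute with a given nontrivial translation, and all functions are periodic.

**Lemma 3.1.** *For every $K$ there is $R\ge K$ with the following property. Let $e\in\mathrm{Diff}^\infty_+(I)$ and $\Delta=e-\mathrm{id}$. There is a smooth $c>0$ such that, on $\{\Delta\neq0\}$, the form $\omega=c\,dx/\Delta$ satisfies*
$$\int_x^{e(x)}\omega=1+\Delta^jz_j,\qquad g^*\omega=(1+\Delta^jz_{j,g})\,\omega$$
*for every $j\ge1$ and every $g\in\mathrm{Diff}^\infty_+(I)$ commuting with $e$. Here $z_j$ and $z_{j,g}$ are smooth on $I$.*

*For $j\le K$, the $C^K$ norms of $\log c$, $z_j$, $z_{j,g}$ and $\log(g^*\omega/\omega)$ are bounded in terms of $K$, $\|\log De\|_R$ and $\|\log Dg\|_R$ only.*

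*Proof.* For $0\le s\le1$ put $x_s=x+s\Delta(x)$. Then $\Delta(x_s)=m_s(x)\Delta(x)$, where
$$m_s(x)=1-s+\int_0^sDe(x_v)\,dv\ \ge\ \min(1,\inf De).$$
Define $\mathcal Lw(x)=\int_0^1w(x_s)m_s(x)^{-1}ds$. Where $\Delta(x)\ne0$, this equals $\int_x^{e(x)}w/\Delta$. For $k\ge0$,
$$\mathcal L(\Delta^kw)=\Delta^k\int_0^1m_s^{k-1}w(x_s)\,ds=\Delta^kb_kw+\Delta^{k+1}S_kw,\tag{3.1}$$
where $b_k=\int_0^1m_s^{k-1}ds>0$ and $S_kw=\int_0^1m_s^{k-1}\int_0^sDw(x_v)\,dv\,ds$. Thus $\mathcal L$ is triangular with respect to the powers of $\Delta$, with invertible diagonal.

*Existence.* Put $w_0=1/b_0$ and $w_{k+1}=-S_kw_k/b_{k+1}$. Then
$$\mathcal L\Big(\sum_{k<j}\Delta^kw_k\Big)=1+\Delta^jS_{j-1}w_{j-1}.$$
Take a bump function $\chi$ equal to $1$ near $0$, and set
$$c=w_0+\sum_{k\ge1}\chi(\Delta/\epsilon_k)\Delta^kw_k .$$
For $k<6K$, choose $\epsilon_k$ in terms of the given bounds so that these terms add up to at most $\frac14\inf w_0$ in absolute value. For $k\ge6K$, choose $\epsilon_k$ so that
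$$\|\chi(\Delta/\epsilon_k)\Delta^{k-j}w_k\|_l\le2^{-k}\min(1,\inf w_0)\qquad(0\le j,l\le k/3).$$
This is possible because the left side is $O(\epsilon_k^{k-j-l})$.

Then $c\ge w_0/2$. For every $j$, the difference $c-\sum_{k<j}\Delta^kw_k$ is $\Delta^j$ times a smooth function, and for $j\le K$ this function has controlled $C^{2K}$ norm. By (3.1), the same holds for $\mathcal Lc-1$.

*Uniqueness.* Suppose $\mathcal Lv=\Delta^jy_j$ with $y_j$ smooth for every $j$. If $v=\Delta^kv_k$, then (3.1) gives $v=\Delta^{k+1}v_{k+1}$, with $v_{k+1}=(y_{k+1}-S_kv_k)/b_k$. So $v$ is divisible by every power of $\Delta$, and each step costs one derivative in the bounds.

*Invariance.* If $g$ commutes with $e$, then $\Delta\circ g=a_g\Delta$, with $a_g=\int_0^1Dg(x_s)ds>0$. Thus $g^*\omega=c_g\,dx/\Delta$, where $c_g=(c\circ g)Dg/a_g$.

We have $\mathcal Lc_g=(\mathcal Lc)\circ g$. This follows by change of variables on $\{\Delta\ne0\}$, is trivial in the interior of $\{\Delta=0\}$, and so holds everywhere by continuity. Hence $\mathcal L(c_g-c)$ is divisible by every power of $\Delta$. Apply the uniqueness step to $v=c_g-c$. ∎

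### Time coordinates

Fix an integer $n$, and let $R$ correspond to $K=3n$. Let $0<\sigma\le1$, and suppose that
$$|D^k\log De|,\ |D^k\log Dg|\lesssim\sigma^{-k}\qquad(0\le k\le R).$$
Apply Lemma 3.1 in the coordinate $x/\sigma$, and let $Y=\Delta/c$, a smooth vector field on $I$. We have $c\asymp1$ and $|D^kc|\lesssim\sigma^{-k}$ for $k\le 3n$.

On each component $J$ of $\{\Delta\ne0\}$, a primitive $\theta=\theta_J$ of $1/Y$ is a diffeomorphism onto $\mathbb R$. Put
$$\hat g=\theta_{gJ}\circ g\circ\theta_J^{-1},\qquad W=|\Delta|\circ\theta_J^{-1}.$$
Since $|D\log W|\lesssim1$, the values of $W$ at points a bounded distance apart are comparable. Write $v=O(W^n)$ if $|D^kv|\lesssim W^n$ for $0\le k\le n$.

The operator $Y\frac{d}{dx}$ preserves divisibility by $\Delta^K$. So at every point where $|\Delta|\le\sigma^2$,
$$\hat e-T_1=O(W^n),\qquad D\hat g-1=O(W^n),\qquad D\hat g\asymp1.\tag{3.2}$$

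To return to the coordinate $x$, assume $|\Delta|\le\sigma^2$ everywhere and $r\le n$. Let $\tilde g$ be the map whose expression in time coordinates is $\hat g+\kappa$. For $\delta\le1$ we have the pointwise implication
$$|\kappa|\lesssim\delta,\quad|D^k\kappa|\lesssim\delta W^r\ \ (1\le k\le r)\quad\Longrightarrow\quad|D^k(\tilde g-g)|\lesssim\sigma^{-r}\delta\ \ (0\le k\le r).\tag{3.3}$$
Indeed, $|D^k\theta|\lesssim|\Delta|^{-k}$, so $\kappa\circ\theta$ and its derivatives are $\lesssim\delta$. If $\phi$ is the flow of $Y$, then
$$\tilde g(x)-g(x)=\kappa(\theta x)\int_0^1Y\big(\phi^{v\kappa(\theta x)}(g(x))\big)\,dv.$$
In the coordinate $x/\sigma$, the field $Y$, its flow for bounded times, and $g$ have bounded derivatives. This proves (3.3).

For the same $Y$, (3.2) and (3.3) hold for *all* $n$ and $r$ if the constants may depend on $e$ and $g$. They remain independent of $J$.

Finally, if $\|\Delta\|_0\le\eta\le\sigma^{6r}$ and $n\ge6r$, interpolation in the coordinate $x/\sigma$ gives
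$$\|Y\|_r\lesssim\sigma^{-r}\eta^{1-r/n}\le\eta^{2/3}.\tag{3.4}$$

## 4. Relations with a common fixed point

A *system* is a pair $(E,N)$, where $N\ge1$ is an integer and $E$ is an endomorphism of $\Gamma$ with $E\gamma_0=0$ and $E^2=NE$. Its *corank* is the rank of $\Gamma/E\Gamma$. For an action $\rho$ put
$$e_i=\rho(E\gamma_i),\qquad\eta=\max_i\|e_i-\mathrm{id}\|_0.$$
We say that $\rho$ *satisfies* $E$ if $\eta=0$.

**Proposition 4.1.** *Let $\rho$ belong to $\mathcal A$ or $\mathcal I$, and suppose the set $F$ of common fixed points of the $e_i$ is nonempty. Then there is a path $\rho_s$ from $\rho$ to an action satisfying $E$, with $\rho_s(\gamma)=\rho(\gamma)$ on $F$ for all $\gamma$.*

*Suppose moreover that $\rho$ ranges in a bounded set, $n\ge6r$, $\eta\le\sigma^{6r}$, and $|D^k\log De_i|\lesssim\sigma^{-k}$ for $0\le k\le R$. Then the path can be chosen with $d_r$-diameter $\lesssim\eta^{n-r-1}+\eta^{2/3}/N$.*

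*Proof.* For the first assertion take $\sigma=1$, noting that $\eta\le1$. Let $Y_i$ be the field that §3 associates with $e_i$.

**Step 1: linearizing coordinates.** Let $J$ be a component of the complement of $F$, and let $e=e_i$ be nontrivial on $J$. By Kopell's lemma, $e$ has no fixed point in $J$. Use its time coordinate on $J$ and on all images of $J$ under $\rho(\Gamma)$.

We have $\sum_kW(\hat e^kt)\le|J|\le1$. By (3.2) and (2.1), the limit
$$H_J=\lim_{k\to+\infty}(\hat e^k-k)$$
is a smooth diffeomorphism conjugating $\hat e$ to $T_1$. It satisfies $|H_J-\mathrm{id}|\lesssim1$ and $\|\log DH_J\|_n\lesssim1$, and $DH_J\to1$ at $+\infty$.

For $g\in\rho(\Gamma)$, the map $H_{gJ}\hat gH_J^{-1}$ commutes with $T_1$ and its derivative tends to $1$ at $+\infty$. Hence it is a translation. If $gJ=J$, denote the amount of this translation by $\tau_J(g)$.

The homomorphism $\tau_J$ has $\tau_J(e)=1$, and its sign records the direction in which $g$ moves $J$. So another choice of $e$ only rescales it. From now on, choose $e=e_i$ with $i$ the least index maximizing $|\tau_J(e_i)|$. This choice is $\Gamma$-invariant and gives $|\tau_J(e_j)|\le1$ for all $j$.

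**Step 2: averaging.** Put
$$P_J=H_J^{-1},\qquad\bar P_J(u)=\int_{-1/2}^{1/2}P_J(u+v)\,dv,\qquad P_{J,s}=(1-s)P_J+s\bar P_J\quad(0\le s\le1).$$
These diffeomorphisms and their inverses satisfy the same bounds as $H_J$. Let $h_s$ equal $\theta_J^{-1}P_{J,s}H_J\theta_J$ on each $J$, and the identity on $F$. It is a homeomorphism, independent of the choice of origins for the $\theta_J$, and it commutes with $\rho(\gamma_0)$. Set $\rho_s=h_s\rho h_s^{-1}$.

Let $g=f_j$ and $g_s=\rho_s(\gamma_j)$, and write $H_{gJ}\hat gH_J^{-1}=T_\tau$. The function
$$\mathcal D(u)=P_{gJ}(u+\tau)-P_J(u)=(\hat g-\mathrm{id})(P_J(u))$$
has derivative $O(W^n)$ by (3.2). Let $\bar{\mathcal D}$ be its average over centered unit intervals. By linearity,
$$\hat g_s-\hat g=\big((1-s)\mathcal D+s\bar{\mathcal D}\big)\circ P_{J,s}^{-1}-\mathcal D\circ P_J^{-1}=O(W^n).$$
So (3.3) gives $|D^k(g_s-g)|\lesssim\sigma^{-r}|\Delta|^{n-r}$ on $J$ for $k\le r$.

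For a fixed action this holds for all $n>r$, uniformly in $J$ and $s$. By the gluing principle, $g_s$ is a smooth diffeomorphism with the same jets as $g$ on $F$. The family $g_s$ is pointwise continuous in $s$ and bounded in every $C^k$, so it is $C^\infty$-continuous. Under the quantitative hypotheses, this path has $d_r$-diameter $\lesssim\eta^{n-r-1}$.

**Step 3: smooth vector fields.** The action $\rho_1$ consists of translations in the charts $\theta_J^{-1}\bar P_J$. So it permutes the fields $\bar Y_J=(\theta_J^{-1}\bar P_J)_*\partial_u$. We have
$$D\bar P_J(u)=(\hat e-\mathrm{id})\big(P_J(u-\tfrac12)\big)=1+O(W^n).$$
Hence $|D^k(\bar Y_J-Y_i)|\lesssim\sigma^{-r}|\Delta|^{n-r}$ for $k\le r$, again for all $n>r$ when the action is fixed. In particular, $\bar Y_J$ is smooth on $\bar J$.

For $\gamma\in E\Gamma$, let $X(\gamma)$ equal $\tau_J(\rho(\gamma))\bar Y_J$ on each $J$, and $0$ on $F$. Its time-one map is $\rho_1(\gamma)$. We claim that $X(\gamma)$ is smooth.

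Let $F_\infty\subset F$ be the set where all $e_j-\mathrm{id}$ are flat. A point of $F\setminus F_\infty$ is isolated in $F$. In dimension one, the Taylor series of a real vector field at a zero is determined by that of its time-one map. Indeed, the linear parts agree, and a first discrepancy at order $k\ge2$ would give a discrepancy at order $k$ between the time-one maps. Since $\rho_1(\gamma)$ is smooth, the one-sided Taylor series of $X(\gamma)$ at such a point agree.

So $X(\gamma)$ is smooth off $F_\infty$. All its derivatives tend to $0$ at $F_\infty$, because the $Y_i$ are flat there and $|\tau_J(e_j)|\le1$. The gluing principle proves the claim. Under the quantitative hypotheses, (3.4) gives $\|X(E\gamma_j)\|_r\lesssim\eta^{2/3}$.

**Step 4: closing the relations.** The fields $X(\gamma)$ commute, are additive in $\gamma$, and are $\rho_1$-invariant. Therefore
$$\rho_{1+s}(\gamma)=\exp\big(-sX(E\gamma)/N\big)\circ\rho_1(\gamma),\qquad0\le s\le1,$$
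is a path of actions, with $d_r$-diameter $\lesssim\eta^{2/3}/N$ under the quantitative hypotheses. Since $E^2=NE$, its endpoint satisfies $E$. ∎

Now suppose that $f_1,\dots,f_d$ have a common fixed point, and apply the proof with $e_i=f_i$. Each component $J$ has a *class*
$$[\tau_J(f_1):\dots:\tau_J(f_d)]\in\mathbb{RP}^{d-1}.$$
*Two components adjacent at a point of $F\setminus F_\infty$ have the same class.* Indeed, some $X(\gamma_i)$ is not flat there, and on each side $X(\gamma_j)=\frac{\tau_J(f_j)}{\tau_J(f_i)}X(\gamma_i)$.

Given a class $[\tau]$ and an integer $Q\ge2$, let $l$ be the least index maximizing $|\tau_l|$, and normalize $\tau_l=1$. Choose integers $1\le q\le Q^d$ and $p_i$ with $|q\tau_i-p_i|\le1/Q$. Then $p_l=q$, so
$$E_{\tau,Q}\gamma_i=q\gamma_i-p_i\gamma_l\quad(1\le i\le d),\qquad N=q,$$
defines a system of corank $2$. For fixed $Q$, only finitely many systems arise in this way.

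**Lemma 4.2.** *On every component $J$ of class $[\tau]$, we have $\|\rho(E_{\tau,Q}\gamma_i)-\mathrm{id}\|_{C^k(J)}\lesssim Q^{-1/2}$. The constant depends only on $k$ and on a bounded set containing $\rho$.*

*Proof.* Use $e=f_l$, $\sigma=1$ and $n\ge(2d+2)k$. Put $\mathcal D_a(u)=P_J(u+a)-P_J(u)-a$. By (3.2), both $\mathcal D_1$ and the derivative of $\mathcal D_{\tau_i}$ are $O(W^n)$. The identity
$$\int_0^1\mathcal D_{\tau_i}(u+v)\,dv=\int_0^{\tau_i}\mathcal D_1(u+v)\,dv$$
then gives $\mathcal D_{\tau_i}=O(W^n)$.

Write $a=q\tau_i-p_i$ as a sum of at most $2q$ terms $\tau_i$ or $\pm1$, with partial sums in $[-2,2]$. Since $\mathcal D_{a+b}(u)=\mathcal D_a(u+b)+\mathcal D_b(u)$, we get $|D^j\mathcal D_a|\lesssim Q^dW^n$ for $j\le n$. The bounds on $P_J$ also give $|D^j\mathcal D_a|\lesssim|a|\le1/Q$.

A weighted geometric mean of these two bounds gives
$$|D^j\mathcal D_a|\lesssim Q^{-1/2}W^{n/(2d+2)}.$$
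Apply (3.3) with $g=\mathrm{id}$ and $\kappa=a+\mathcal D_a\circ H_J$. ∎

## 5. Relations without a common fixed point

Fix $r\ge1$, a bounded set $\mathcal K\subset\mathcal A$, and $V>1$ exceeding all $\|\log Df_i\|_1$ on $\mathcal K$.

**Constants.** The letter $C$ denotes *exponents* that depend only on $d$ and $V$ and may change from line to line. We choose the following, in this order:

* a large integer $B$, depending only on $d$ and $V$;
* large integers $A$, $A'$ and $n$;
* the integer $R$ that §3 associates with $n$;
* a small $\sigma_0>0$.

Constants in $\lesssim$ may depend on $\mathcal K$, $r$ and these integers, and on nothing else. Since $\sigma_0$ is chosen last, they can be absorbed by enlarging an exponent.

Call $e$ *regular at scale $\sigma$* if $\|\log De\|_0<V$ and $\|D^k\log De\|_0<\sigma^{-k}$ for $1\le k\le R$. We say that $\rho$ *almost satisfies* $(E,N)$ *at scale* $\sigma$ if all $e_i$ are regular at scale $\sigma$ and
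$$\eta<\sigma^A,\qquad\eta^{4d}\max(N,|E\gamma_1|,\dots,|E\gamma_d|)<1.$$
This is an open condition on $\rho$.

**Proposition 5.1.** *If a rational $\rho\in\mathcal K$ almost satisfies $(E,N)$ at a scale $\sigma\le\sigma_0$, then it is joined to an action satisfying $E$ by a path that stays within $d_r$-distance $\eta^{1/2}/N$ of $\rho$.*

The proof is an induction. The next lemma produces much more accurate relations at a finer scale. Once those are closed, we can close the original ones.

### 5.1 Passing to a finer scale

**Lemma 5.2.** *Let $\rho\in\mathcal K$, $\xi\in\Gamma$ and $\sigma\le\sigma_0$. Put*
$$e=\rho(\xi),\qquad\Delta=e-\mathrm{id},\qquad\beta=\alpha(\xi),\qquad\zeta=\min(\max\Delta,\sigma^2).$$
*Suppose that $e$ or $e^{-1}$ is regular at scale $\sigma$, that $0<\beta\le\sigma^A$, and that $|\xi|\le\zeta^{-4d}$. Then $\rho$ almost satisfies a system $(E',N')$ of corank at most $2$ at a scale $\sigma'\le\beta$.*

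*Proof.* Note that $\beta\le\zeta$ and $0<\Delta<1$.

Call a map $g$ *moderate* if $\beta^C\le Dg\le\beta^{-C}$ and $|D^k\log Dg|\le\beta^{-Ck}$ for $1\le k\le R$. Moderate maps are stable under inversion and under a bounded number of compositions. By (2.1), a product of at most $\beta^{-C}$ moderate maps is moderate if all partial products have derivative in $[\beta^C,\beta^{-C}]$.

**Step 1: the shape of $\Delta$.** Since $\Delta>0$ and $|D^2\Delta|\lesssim1/\sigma$, we have $|D\Delta|^2\lesssim\Delta/\sigma$. So $\Delta^{-1/2}$ varies by $\lesssim\sigma^{-1/2}$ on each fundamental domain $[x,e(x)]$. Consequently, for $k\ge1$,
$$\sigma k^{-2}\lesssim\Delta(y)/\Delta(x)\lesssim k^2/\sigma\qquad\text{if }e^{-k}(x)\le y\le e^k(x).\tag{5.1}$$
Every point is within $2/\beta$ fundamental domains of a point where $\Delta=\beta$. So the same bound on $\Delta^{-1/2}$ gives $\Delta\gtrsim\sigma\beta^2$, and hence $\Delta\ge\beta^3$.

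Let $p_i/q_i$ be the last convergent of $\alpha(\gamma_i)$ with $q_i\le\zeta^{-3}$. We claim that
$$|q_i\alpha(\gamma_i)-p_i|\le\beta\zeta^{-2}.\tag{5.2}$$
We may assume the left side exceeds $\beta$. Let $x_*$ maximize $\Delta$. The interval between $x_*$ and $f_i^{q_i}(x_*)-p_i$ then contains a fundamental domain of $e$ of length $\gtrsim\zeta$. By Lemma 2.1(1), one of its iterates $J$ has length at most $3\zeta^3$ and contains a fundamental domain of length $\gtrsim\zeta|J|$.

On $J$, the function $\sqrt\Delta$ varies by $\lesssim\sigma^{-1/2}|J|$, which is much smaller than $(\zeta|J|)^{1/2}$. So $\Delta\gtrsim\zeta|J|$ throughout $J$. Thus $\lesssim1/\zeta$ iterates of $e$ suffice to cross $J$, which proves (5.2).

We deduce that, for all $\gamma\ne0$ and all $x$,
$$(\zeta/|\gamma|)^C\le\Delta(\rho(\gamma)x)/\Delta(x)\le(|\gamma|/\zeta)^C.\tag{5.3}$$
Indeed, modulo $\gamma_0$, write $\gamma=\sum j_i\gamma_i+\sum b_i(q_i\gamma_i-p_i\gamma_0)$ with $0\le j_i<q_i$. The ratio $\Delta\circ g/\Delta$ is an average of $Dg$ when $g$ commutes with $e$, so Lemma 2.1(2) handles the first sum. The second is handled by (5.1) and (5.2).

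**Step 2: a subgroup that stays where $\Delta$ is small.** Let $q=\mathrm{lcm}(q_1,\dots,q_d)\le\zeta^{-3d}$. Define $\pi:\Gamma\to\mathbb Z$ by $\pi(\gamma_0)=q$ and $\pi(\gamma_i)=qp_i/q_i$. The fractions are reduced, so there is $\mu\in\Gamma$ with $\pi(\mu)=1$ and $|\mu|\le\zeta^{-C}$. By (5.2),
$$|q\alpha(\gamma)-\pi(\gamma)|\le|\gamma|\,\beta\zeta^{-C}.\tag{5.4}$$

The elements $\lambda_i=\gamma_i-\pi(\gamma_i)\mu$, $0\le i\le d$, generate $\Lambda=\ker\pi$. Choose integers $k_i$ such that $\bar\lambda_i=\lambda_i-k_i\xi$ has $0\le\alpha(\bar\lambda_i)<\beta$. By (5.4), $\bar\lambda_i$ is a word of length at most $\zeta^{-C}$ in the letters $\pm\gamma_j$ and $\pm\xi$.

Let $x_0$ minimize $\Delta$. Take the time coordinate of $e$ with $\theta(x_0)=0$, and put $J_0=\theta^{-1}[-20,20]$. On $J_0$ we have $\Delta\lesssim\beta$. By (5.3) and (5.4), the following quantities are all at most $\beta\zeta^{-C}$:

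* the numbers $q\beta$, $|\pi(\xi)|$ and $|q\alpha(\mu)-1|$;
* the values of $\Delta$ on the images of $J_0$ under partial products of the words $\bar\lambda_i$.

Fix $B\ge2$ at least twice this exponent $C$, and take $A>2B$. There are two cases.

*Case I: $\beta<\zeta^B$.* The quantities above are at most $\beta^{1/2}$. In particular $\pi(\xi)=0$.

*Case II: $\beta\ge\zeta^B$.* Then $\zeta<\sigma^2$, so $\Delta\le\zeta\le\beta^{1/B}$ everywhere. In this case we redefine $\Lambda=\Gamma$ and $\lambda_i=\gamma_i$, and define $\bar\lambda_i$ from these as before.

In both cases $\xi\in\Lambda$, and the words $\bar\lambda_i$ have length at most $\beta^{-C}$. Their partial products keep $J_0$ inside $\{\Delta\le\beta^{1/B}\}$, where (3.2) applies. Write $\hat\rho=\theta\rho\theta^{-1}$ and $n_1=\lfloor n/(2B)\rfloor$. For $n$ large, (2.1) gives
$$\|\log D\hat\rho(\bar\lambda_i)\|_{C^n[-20,20]}\lesssim\beta^{n_1},\tag{5.5}$$
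and likewise for the partial products. Since $\beta^3\lesssim Y\lesssim1$, the partial products have derivative in $[\beta^C,\beta^{-C}]$ in the coordinate $x$. So $\rho(\bar\lambda_i)$ is moderate on $J_0$.

**Step 3: a moderate coordinate on $\mathbb R/e$.** We control only $3n$ derivatives of $c$, and we need to recover all $R$ derivatives. Let $\tilde c$ be the Taylor polynomial of $c$ at $x_0$ of degree $3n-1$, and put $\tilde\theta(x)=\int_{x_0}^x\tilde c/\Delta$ on $J_0$. This map is moderate.

Since $|J_0|\lesssim\beta$, the map $\tilde\theta\theta^{-1}$ is within $\lesssim(\beta/\sigma)^{3n}\le\beta^n$ of the identity in $C^n$. So $\tilde\theta e\tilde\theta^{-1}$ is moderate and $O(\beta^n)$-close to $T_1$ in $C^n$ on $[-10,10]$. Let $\Xi$ straighten it. Put $\Psi=\tilde\theta^{-1}\Xi$, and extend it to $\mathbb R$ by $\Psi T_1=e\Psi$. On $[-5,5]$, the map $\Psi$ is moderate and $\theta\Psi$ is $O(\beta^n)$-close to the identity in $C^n$.

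The maps $G_i=\Psi^{-1}\rho(\bar\lambda_i)\Psi$ commute with $T_1$ and move points by less than $1$. They are therefore moderate on $\mathbb R$, and (5.5) gives $\|\log DG_i\|_{n_1}\lesssim\beta^{n_1}$. Use this for $k\le n_1$, and moderateness with the exponent increased by one for $k>n_1$. We obtain
$$|D^k\log DG_i^{\pm1}|\lesssim\beta^{n_1}\beta^{-Ck}\qquad(0\le k\le R).\tag{5.6}$$

**Step 4: the new system.** Let $Q=\lceil\beta^{-A'}\rceil$.

In Case II, choose $1\le N'\le Q^d$ and integers $\nu_i$ with $|N'\alpha(\gamma_i)-\nu_i|\le1/Q$. Put $E'\gamma_0=0$ and $E'\gamma_i=N'\gamma_i-\nu_i\gamma_0$.

In Case I, choose $1\le N_0\le Q^d$ and a homomorphism $\nu:\Gamma\to\mathbb Z$ with $\nu(\gamma_0)=0$ and
$$\big|N_0\big(q\alpha(\gamma_i)-\pi(\gamma_i)\big)/\beta-\nu(\gamma_i)\big|\le1/Q.$$
Put $N'=qN_0$ and
$$E'\gamma=N'\gamma-N_0\pi(\gamma)\gamma_0-\nu(\gamma)\xi.$$
We have $|\nu(\xi)-N'|\le|\xi|/Q<1$. So $E'$ kills both $\xi$ and $\gamma_0$.

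In both cases $(E',N')$ is a system of corank at most $2$, and
$$E'\Gamma\subset\Lambda,\qquad|\alpha(E'\gamma_i)|\le1/Q,\qquad N',\,|E'\gamma_i|\le Q^d\beta^{-C}.$$

An element $\sum c_j\gamma_j$ of $\Lambda$ equals $\sum c_j\lambda_j$. So, with $e_i'=\rho(E'\gamma_i)$, the map $\Psi^{-1}e_i'\Psi$ is an integer translation composed with at most $Q^d\beta^{-C}$ maps $G_j^{\pm1}$. Take $n$ so large that $Q^d\beta^{n_1-C}\le1/Q$. By (5.6) and (2.1), this map is moderate, with an exponent independent of $A'$, and its derivative is within $\lesssim1/Q$ of $1$. Its translation number is at most $1/(Q\beta)$ in absolute value. Therefore
$$e_i'\text{ is moderate and }\ |e_i'-\mathrm{id}|\le\beta^{-C}/Q\tag{5.7}$$
on $J_1=[e^{-1}(x_0),e^2(x_0)]$.

**Step 5: extending (5.7) to the whole line.** Let $p_i'/q_i'$ be the last convergent of $\alpha(\gamma_i)$ with $q_i'\le10d|\xi|/\beta$. Define a homomorphism $\alpha'$ by $\alpha'(\gamma_0)=1$ and $\alpha'(\gamma_i)=p_i'/q_i'$. Then $|\alpha'(\xi)-\beta|\le\beta/10$.

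Every element of $\alpha'(\Gamma)$ equals $\alpha'(w)$ for some $w=\sum_{i\ge0}j_i\gamma_i$ with $0\le j_i<q_i'$ for $i\ge1$. Such a $w$ has $|\alpha(w)-\alpha'(w)|\le\beta/10$, and $\rho(w)$ is moderate by Lemma 2.1(2).

So for each integer $k$ there is such a $w$ with $e^{k-1}<\rho(w)<e^{k+1}$. The intervals $\rho(w)J_1$ therefore cover $\mathbb R$. Since $e_i'$ commutes with $\rho(w)$, (5.7) holds on $\mathbb R$.

Interpolation gives $\|De_i'-1\|_0^2\le\beta^{-C}/Q$. Choose $\sigma'=\beta^C$ from the moderateness bound, and then choose $A'$ large. The $e_i'$ are regular at scale $\sigma'$, and $\eta'=\max_i\|e_i'-\mathrm{id}\|_0$ satisfies $\eta'<\sigma'^A$ and $\eta'^{4d}Q^d\beta^{-C}<1$. ∎

### 5.2 Proof of Proposition 5.1

Fix $\rho$. We argue by induction on $\beta=\max_i|\alpha(E\gamma_i)|$, which lies in the discrete group $\alpha(\Gamma)$. We may assume $\eta>0$. If $\beta=0$, the $e_i$ have a common fixed point. Proposition 4.1 then gives the result, because $N<\eta^{-4d}$.

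Suppose $\beta>0$. Choose $\xi=\pm E\gamma_i$ with $\alpha(\xi)=\beta$, and put $e=\rho(\xi)$. Every $e_j$ lies between $e^{-2}$ and $e^2$. So Lemma 5.2 applies with $\zeta=\max\Delta\in[\eta/2,\eta]$, and we keep the notation of its proof.

We have $|\alpha(E'\gamma_i)|\le1/Q<\beta$. By induction, $\rho$ is joined to an action $\rho'$ satisfying $E'$ by a path staying within $d_r$-distance $\beta^{A/2}/N'$ of $\rho$. For $A$ large, this is at most $\eta^{1/2}/N$. It remains to continue the path from $\rho'$.

**Admissible actions.** Write $\theta(x+1)=\theta(x)+L$ and $a_i=L\alpha(\gamma_i)$. We have $\int_0^LW\lesssim1$, and $\hat f_i-T_{a_i}$ vanishes somewhere. So (3.2) gives
$$|\hat f_i-T_{a_i}|\lesssim\eta^{n-1},\qquad D\hat f_i-1=O(W^n),\qquad L\asymp1/\beta.\tag{5.8}$$

Let $m=r+4d+2$. Call an action of $\Gamma$ on $\mathbb R$, with generators $F_0=T_L,F_1,\dots,F_d$, *admissible* if
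$$|F_i-T_{a_i}|\lesssim\eta^m,\qquad|D^k(F_i-\mathrm{id})|\lesssim W^m\quad(1\le k\le r).$$
By (3.3) and (5.8), the pullback by $\theta$ of an admissible action is an element $\tilde\rho\in\mathcal A$ with
$$d_r(\tilde\rho,\rho)\lesssim\sigma^{-r}\eta^{m-r}\le\eta/N.\tag{5.9}$$

Put $\hat\rho'=\theta\rho'\theta^{-1}$. The change of coordinate costs a factor $\beta^{-Cr}$. So for $A$ large,
$$\|\hat\rho'(\gamma_i)-\hat f_i\|_r\le\delta:=\beta^{A/3}/N'.$$
Since $W\ge\beta^3$, the action $\hat\rho'$ is admissible. We take $n$ large enough that $\beta^{n_1}\le\delta$. In Steps A, B and C we join $\hat\rho'$ to an action by translations, through admissible actions. All distances in these steps are $C^r$ distances.

**Step A: linearizing $\Lambda$.** We construct a diffeomorphism $H$ of $\mathbb R$ conjugating $\hat\rho'(\Lambda)$ to translations. It will be $O(\eta^{A/4})$-close to the identity for $|t|\lesssim L$.

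In Case II, $\eta\lesssim\beta^{1/B}$. So each $\hat\rho'(\gamma_i)$ is $O(\delta)$-close to a translation, and its $N'$-th power is a power of $T_L$. Averaging gives $H$.

In Case I, words of length at most $\eta^{-C}$ remain close to translations, by (5.8). Replacing the letters one at a time gives
$$\|\hat\rho'(\gamma)-\hat\rho(\gamma)\|_r\lesssim\delta_1:=\eta^{-C}\delta\qquad\text{for }\gamma=\xi,\bar\lambda_0,\dots,\bar\lambda_d.$$
Let $\Xi$ straighten $\hat\rho'(\xi)$. By (5.5), the maps $\Xi^{-1}\hat\rho'(\bar\lambda_i)\Xi$, which commute with $T_1$, are $O(\delta_1)$-close to translations. Their $N'$-th powers are integer translations, since $E'\bar\lambda_i=N'\bar\lambda_i-\nu(\bar\lambda_i)\xi$. Averaging gives a map $H_0$, within $O(N'\delta_1)$ of the identity, that conjugates them to translations.

Now $\Xi(u+k)=\hat\rho'(\xi)^k\Xi(u)$, and each factor is pointwise within $\lesssim W^n+\delta_1$ of $T_1$. Summing along orbits, $\Xi$ is within $\lesssim\eta^{n-1}+L\delta_1$ of the identity for $|u|\lesssim L$. So $H=H_0\Xi^{-1}$ has the required properties when $A$ is large. It conjugates $\hat\rho'(\xi)$ to $T_1$.

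**Step B (Case I only): linearizing the remaining generator.** This deformation need not be small compared with $\min W$. We therefore confine it to places where $W\ge\eta^C$.

Let $\Sigma_0=H\hat\rho'H^{-1}$ and $M=\Sigma_0(\mu)$. The map $M$ commutes with the translations $\Sigma_0(\Lambda)$, which include $T_1$. Since $|\alpha(\mu)|\le2$, it is $O(\eta^{A/4})$-close to $T_{L\alpha(\mu)}$ on $[0,1]$, and hence everywhere. For $0\le s\le1$, $\lambda\in\Lambda$ and $j,k\in\mathbb Z$, put
$$M_s=(1-s)M+sT_{L\alpha(\mu)},\qquad\Sigma_s(\lambda+k\mu)=\Sigma_0(\lambda)M_s^k,\qquad Z_{j,s}=M_s^jM^{-j}.$$
Each $\Sigma_s$ is an action, $\Sigma_1$ consists of translations, and
$$\Sigma_s(\gamma)\,Z_{j,s}=Z_{j+\pi(\gamma),s}\,\Sigma_0(\gamma).\tag{5.10}$$

Take $x_*\in[x_0,x_0+1]$. Put $t_j=\theta(x_*)+jL/q$ and $I_j=[t_j+1,t_{j+1}-1]$. These intervals are long, since $L/q\gtrsim\beta^{-1/2}$.

Define $K_s=Z_{j,s}H$ on $I_j$ for $0\le j\le q$. Across the gaps of length $2$, interpolate between the two formulas with a fixed cutoff. By (5.10), $K_sT_L=\Sigma_s(\gamma_0)K_s$ on $I_0$, and we use this relation to extend $K_s$ to $\mathbb R$. Then $K_0=H$, and $K_s=Z_{j,s}H$ on every $I_j$, $j\in\mathbb Z$.

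Since $q\le\eta^{-C}$, the map $K_s$ is $O(\eta^{A/5})$-close to the identity for $|t|\lesssim L$. So $K_s^{-1}\Sigma_sK_s$ is a path of actions that starts at $\hat\rho'$ and sends $\gamma_0$ to $T_L$. Its generators are $O(\eta^{A/5})$-close to the $T_{a_i}$.

By (5.10), the $i$-th generator agrees with $\hat\rho'(\gamma_i)$ at each $t\in I_j$ such that $\hat\rho'(\gamma_i)(t)\in I_{j+\pi(\gamma_i)}$. By (5.4), $|a_i-\pi(\gamma_i)L/q|\le\eta^{-C}$. So the generators change only within distance $\eta^{-C}$ of the points $t_j$.

For $0\le j<q$, (5.4) and (5.8) show that $t_j$ is within $\eta^{-C}$ of $\theta(\rho(j\mu)x_*)$. Since $\Delta(x_*)\ge\eta/2$, (5.3) and (5.1) give $W\ge\eta^C$ wherever the generators change. If $A\ge5Cm$, the whole path is therefore admissible.

**Step C: linear interpolation.** In both cases we have reached an admissible action that is conjugated to translations by a map close to the identity on $[0,L]$, namely $H$ or $K_1$. Multiply this map by a constant so that it commutes with $T_L$, and call the inverse $P$. Then $\|P-\mathrm{id}\|_r\lesssim\eta^{A/5}$, and the generators are $F_i=PT_{b_i}P^{-1}$ with $|b_i-a_i|\lesssim\eta^m$.

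For $P_s=(1-s)P+s\,\mathrm{id}$, we have the identity
$$P_sT_{b_i}P_s^{-1}-T_{b_i}=(1-s)\,(F_i-T_{b_i})\circ P\circ P_s^{-1}.$$
So these actions are admissible. They end at the action by the translations $T_{b(\gamma)}$, where $b(\gamma_0)=L$ and $b(\gamma_i)=b_i$.

**Step D: closing $E$.** We have $|b(E\gamma_i)|\lesssim L\beta+\eta^{m-4d}\lesssim1$. Replace $b$ by $b-\frac sN\,b\circ E$, for $0\le s\le1$. In the coordinate $x$, this composes each generator with the flow of $Y$ for a time $\lesssim1/N$. By (3.4), the action moves by $\lesssim\eta^{2/3}/N$. The endpoint satisfies $E$.

Together with (5.9), this shows that the whole path stays within $\eta^{1/2}/N$ of $\rho$ when $\sigma_0$ is small. ∎

## 6. Proofs of the theorems

**Lemma 6.1.** *Let $\mathcal K$ and $r$ be as in §5, and let $\rho\in\mathcal K$ be irrational. Then $\rho$ almost satisfies systems of corank at most $2$ at arbitrarily small scales.*

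*Proof.* Pick $i$ with $\alpha(\gamma_i)$ irrational.

If this number is Diophantine, then $f_i$, and hence the whole action, is smoothly conjugate to translations. Choose $1\le N\le Q^d$ and $\nu_j$ with $|N\alpha(\gamma_j)-\nu_j|\le1/Q$, and put $E\gamma_j=N\gamma_j-\nu_j\gamma_0$. Then $\|e_j-\mathrm{id}\|_{R+1}=O(1/Q)$ and $|E\gamma_j|=O(Q^d)$. So $\rho$ almost satisfies $E$ at any given scale once $Q$ is large.

Otherwise the number is Liouville. Let $p/q$ be a convergent with $q$ large. By Denjoy's inequality, Lemma 2.1(2) and (2.1), the map $f_i^q-p$ is regular at scale $\sigma=q^{-C}$. For infinitely many convergents, $|q\alpha(\gamma_i)-p|\le\sigma^A$. Apply Lemma 5.2 to $\xi=\pm(q\gamma_i-p\gamma_0)$. ∎

**Actions satisfying a system of corank at most 2.** The group $\mathrm{Diff}_+(\mathbb R)$ is torsion-free. So such actions in $\mathcal A$ factor through the torsion-free quotient of $\Gamma/E\Gamma$. This quotient has a basis $(\mu)$ or $(\mu,\lambda)$ in which $\gamma_0=q\mu$ with $q\ge1$. The map
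$$k=\frac1q\sum_{j=0}^{q-1}\Big(\rho(j\mu)-\frac jq\Big)$$
commutes with $T_1$ and conjugates $\rho(\mu)$ to $T_{1/q}$. In the second case, $h=k\rho(\lambda)k^{-1}$ commutes with $T_{1/q}$.

Conversely, any such data $k$ and $h$ define an action satisfying $E$. These data form a convex set, and both constructions are continuous in every $C^r$ topology. Ascoli's theorem and convex interpolation give the following.

**Lemma 6.2.** *Consider a sequence in $\mathcal A$ satisfying a fixed system of corank at most $2$, whose generators and their inverses are bounded in $C^{r+1}$. For every $\epsilon>0$, infinitely many of its terms are pairwise joined by paths in $\mathcal A$ of $d_r$-diameter less than $\epsilon$.* ∎

### Proof of Theorem B

Fix $r$, and take a system from Lemma 6.1 at a very small scale.

Suppose $\alpha(E\Gamma)\ne0$. The derivation of (5.8) and (5.9) did not use rationality. The action by the translations $T_{a_i}$ is admissible, so its pullback by $\theta$ is $O(\eta)$-close to $\rho$. This pullback is a smooth conjugate of the action by the translations $T_{\alpha(\gamma_i)}$.

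Suppose instead that $\alpha(E\Gamma)=0$. By Denjoy's theorem, $\rho$ is topologically conjugate to translations, so it satisfies $E$. The corresponding $h$ induces a diffeomorphism of $\mathbb R/\frac1q\mathbb Z$ with irrational rotation number. Apply Yoccoz's theorem for $d=1$ to $h$. ∎

In particular, rational actions are dense in $\mathcal A$.

### Proof of Theorem A

Let $\mathcal X$ be $\mathcal A$ or $\mathcal I$. We will prove the following statement.

> $(*)$ If rational actions $\rho_j$ converge to $\rho\in\mathcal X$, and $U$ is a neighborhood of $\rho$, then infinitely many $\rho_j$ lie in one path component of $U$.

**Why $(*)$ implies local path-connectedness.** Apply $(*)$ successively to a decreasing neighborhood basis of $\rho$, extract a diagonal subsequence, and concatenate the paths. This joins some $\rho_j$ to $\rho$ within $U$. Since the sequence was arbitrary, all rational actions close enough to $\rho$ are joined to $\rho$ within $U$.

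This holds at every point of an open set $U$, and rational actions are dense. So every point near $\rho$ is joined within $U$ to a rational action near $\rho$, and then to $\rho$. Hence the path components of $U$ are open.

To prove $(*)$, we may assume that $U$ is a $d_r$-ball. In the circle case we use §5 with $\mathcal K=\{\rho,\rho_1,\rho_2,\dots\}$ and with $r+1$ in place of $r$.

**(a) Suppose $\rho\in\mathcal A$ almost satisfies systems of corank at most $2$ at arbitrarily small scales.** Fix one at a very small scale. For large $j$, the action $\rho_j$ almost satisfies it too. Proposition 5.1 joins $\rho_j$ to an action satisfying it, by a path that is small for $d_{r+1}$. Lemma 6.2 then proves $(*)$. By Lemma 6.1, this covers all irrational $\rho$.

**(b) Reduction of the rational case.** Let $\rho\in\mathcal A$ be rational. Choose a basis $\mu,\lambda_1,\dots,\lambda_d$ of $\Gamma$ with $\alpha(\mu)>0$ and $\alpha(\lambda_i)=0$. Let $\mathcal A'$ be defined like $\mathcal A$, with $\mu$ in place of $\gamma_0$.

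Fix a smooth, compactly supported $\chi\ge0$ of integral $1$, positive on $[0,1]$. For a diffeomorphism $g>\mathrm{id}$ of $\mathbb R$, the map
$$c_g(x)=\int_0^x\sum_{k\in\mathbb Z}(g^k)^*\Big(\chi\big(y/g(0)\big)\frac{dy}{g(0)}\Big)$$
conjugates $g$ to $T_1$. It depends continuously on $g$, for $C^\infty$ convergence on compact sets.

Normalizing the image of $\mu$ in this way defines a continuous map $\Phi$ from a neighborhood of $\rho$ to $\mathcal A'$, which preserves rationality. Normalizing the image of $\gamma_0$ defines a continuous map $\Phi'$ from a neighborhood of $\Phi(\rho)$ to $\mathcal A$. The composite $\Phi'\Phi$ conjugates each action $\tilde\rho$ by a diffeomorphism $k_{\tilde\rho}$ that commutes with $T_1$ and is continuous in $\tilde\rho$.

Apply $\Phi'$ and conjugate by $k_\rho^{-1}$. This turns small paths between the $\Phi(\rho_j)$ into small paths between conjugates of the $\rho_j$ by maps tending to the identity. Those maps are joined to the identity linearly. So $(*)$ at $\Phi(\rho)$ implies $(*)$ at $\rho$.

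We may therefore assume that $\alpha(\gamma_1)=\dots=\alpha(\gamma_d)=0$ for $\rho$. Let $v_j\in\mathbb R^d$ be the vector of translation numbers of $\rho_j(\gamma_1),\dots,\rho_j(\gamma_d)$. After passing to a subsequence, either all $v_j$ are nonzero or all are zero.

**(c) Suppose all $v_j\neq0$.** We may assume that $v_j/|v_j|\to\tau$, viewed as a linear form on $\langle\gamma_1,\dots,\gamma_d\rangle$. If $\tau(\gamma)>0$, then $\rho_j(\gamma)>\mathrm{id}$ for large $j$, so $\rho(\gamma)\ge\mathrm{id}$. It follows that every component $J$ for $\rho$ has class $[\tau]$.

By Lemma 4.2, the system $E_{\tau,Q}$ has $\|e_i-\mathrm{id}\|_{R+1}\lesssim Q^{-1/2}$, while $N$ and $|E_{\tau,Q}\gamma_i|$ are $\lesssim Q^d$. So $\rho$ almost satisfies it at any given scale when $Q$ is large, and (a) applies.

**(d) Suppose all $v_j=0$, or $\mathcal X=\mathcal I$.** Fix a large $Q$. For each of the finitely many systems $E$ of the form $E_{\tau,Q}$, let $\Omega_{j,E}$ be the union of the components $J$ for $\rho_j$ whose class yields $E$. Let $\rho_{j,E}$ be the action in which $\gamma_1,\dots,\gamma_d$ act as in $\rho_j$ on $\Omega_{j,E}$, and trivially elsewhere.

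Components adjacent at a non-flat common fixed point have the same class. So the $\rho_{j,E}$ are smooth by the gluing principle, and they form a bounded set with bounds independent of $Q$.

Apply Lemma 4.2 and Proposition 4.1 with $\sigma=1$. They join $\rho_{j,E}$ to an action satisfying $E$, by a path supported in $\Omega_{j,E}$ of $d_{r+1}$-diameter $\lesssim Q^{-1/3}$. For fixed $j$ the sets $\Omega_{j,E}$ are disjoint, so these paths combine into a path from $\rho_j$ with the same bound.

The group $\langle\gamma_1,\dots,\gamma_d\rangle/E\Gamma$ has rank one. So the endpoint has the form
$$\gamma_i\longmapsto\prod_E(\mathrm{id}+u_{j,E})^{\nu_{E,i}}.\tag{6.1}$$
Here the integers $\nu_{E,i}$ do not depend on $j$, and $u_{j,E}$ vanishes outside $\Omega_{j,E}$. The diffeomorphisms $\mathrm{id}+u_{j,E}$ are fixed words in the deformed generators, so they and their inverses are bounded in $C^{r+1}$ as $j$ varies. Pass to a subsequence with $u_{j,E}\to u_E$ in $C^r$.

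Let $O_E$ be the open set where the $r$-jet of $u_E$ is nonzero. The zeros of $u_E$ in $O_E$ are isolated, and $u_Eu_{E'}=0$ for $E\neq E'$. Hence the sets $O_E$ are pairwise disjoint.

There are smooth cutoffs $\chi_E$, with closed support in $O_E$, for which $\|(1-\chi_E)u_E\|_r$ is arbitrarily small. Indeed, a cutoff at distance about $\delta$ from the complement of $O_E$ has $k$-th derivative $O(\delta^{-k})$, while $D^ku_E=o(\delta^{r-k})$ there.

For large $j$ and $j'$, move linearly from $u_{j,E}$ to $\chi_Eu_{j,E}$, then to $\chi_Eu_{j',E}$, and then to $u_{j',E}$, simultaneously for all $E$. At every stage the functions are nonzero on pairwise disjoint sets and are $C^r$-close to the $u_E$. So (6.1) defines a path of smooth actions of arbitrarily small $d_r$-diameter. This completes the proof of $(*)$, and so of local path-connectedness.

**Path-connectedness.** For $\mathcal I$, apply Proposition 4.1 with $E\gamma_i=\gamma_i$ for $i\ge1$ and $N=1$. It joins any action to the trivial one.

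In $\mathcal A$, density and local path-connectedness join any action to a rational one, say with $\alpha(\Gamma)=\frac1q\mathbb Z$. Apply Proposition 4.1 with $E\gamma=q\gamma-q\alpha(\gamma)\gamma_0$ and $N=q$. This system has corank one, so the endpoint is smoothly conjugate to an action by translations. Join the conjugacy to the identity linearly. The actions by translations form a copy of $\mathbb R^d$, which is path-connected. ∎
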